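\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label={\rm (\arabic*)}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}

\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bT{\mathbb T}
\def\bE{\mathbb E}\def\bP{\mathbb P}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cA{\mathcal A}
\def\cD{\mathcal D}\def\cU{\mathcal U}\def\cP{\mathcal P}
\def\dist{{\rm dist}}\def\Leb{{\rm Leb}}\def\Sing{{\rm Sing}}

\begin{document}

\title{Mixing time changes for smooth flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every ergodic volume-preserving smooth flow on a closed $d$-dimensional manifold, with or without singularities, becomes mixing after an arbitrarily small time change of class $C^r$ for any $r<(d-1)/2$, and acquires countable Lebesgue spectrum for any $r<(d-1)/4$. If the entropy is positive, a H\"older time change turns it into a $K$-flow. The general theorems of Kochergin and Ornstein-Smorodinsky gave only continuous time changes. Our results hold for general invariant measures: one random $C^r$ time change is almost surely mixing for each ergodic measure of dimension greater than $1+2r$. Examples in Anosov flows show that the factor $2$ in this statement cannot be lowered.
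\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A time change keeps the orbits of a flow and alters the speed along them. It preserves ergodicity, but it can create or destroy mixing. It has been known since the 1970s that every aperiodic ergodic flow can be made mixing by a continuous time change, and that $C^\infty$ time changes do not always suffice. This leaves the question of how smooth a mixing time change of a general flow can be. We show that the number of available derivatives is proportional to the dimension. For volume-preserving flows the result reads as follows.

\begin{thm}\label{thm.volume}
Let $\varphi$ be a $C^\infty$ flow on a closed manifold of dimension $d\ge2$ which preserves a smooth volume and is ergodic for it, and let $r>0$. In the space of $C^r$ time changes of $\varphi$:
\begin{enumerate}
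\item mixing flows are dense if $r<(d-1)/2$;
\item flows with countable Lebesgue spectrum are dense if $r<(d-1)/4$;
\item $K$-flows are dense if the volume has positive entropy and $r<1/2$.
\end{enumerate}
\end{thm}

Here {\it countable Lebesgue spectrum} means that the flow acts on the square-integrable functions of mean zero as a countably infinite sum of copies of the translation group of $L^2(\bR)$. In particular, a $C^1$-small change of speed produces mixing as soon as $d\ge4$, and countable Lebesgue spectrum as soon as $d\ge6$.

\subsection{Time changes}

In what follows $M$ is a closed Riemannian manifold of dimension $d\ge2$, and $\varphi_t$ is the flow of a $C^\infty$ vector field $X$. The set $\Sing(X)$ of zeros of $X$ is arbitrary. For real $r>0$, $C^r(M)$ is the usual Banach space, which is a H\"older space when $r$ is not an integer. A positive function $\tau\in C^r(M)$ defines the {\it time change} $\varphi^\tau$ by
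\[
\varphi^\tau_t(x)=\varphi_s(x),\qquad\text{where } t=\int_0^s\tau(\varphi_u x)\,du .
\]
If $\mu$ is an ergodic invariant probability measure for $\varphi$, then $\mu_\tau:=\tau\mu/\int\tau\,d\mu$ is one for $\varphi^\tau$. The {\it transverse dimension} of $\mu$ is
\[
\delta(\mu):=\liminf_{\rho\to0}\frac{\log\mu(B(x,\rho))}{\log\rho}-1 .
\]
The right side is invariant under the flow, so it is constant $\mu$-almost everywhere. It equals $d-1$ when $\mu$ is absolutely continuous.

\begin{dfn}\label{dfn.as}
Let $\bP$ be a compactly supported Borel probability measure on $C^r(M)$. A property of $(\varphi^\tau,\mu_\tau)$ holds {\rm $\bP$-almost surely} if, for every $\tau_0\in C^r(M)$, it holds with $\tau=\tau_0+\psi$ for $\bP$-almost every $\psi$ such that $\tau_0+\psi>0$.
\end{dfn}

This is the notion behind prevalence in the sense of Hunt-Sauer-Yorke \cite{HSY}. It implies density among positive functions: to approximate $\tau$, take $\tau_0=\tau-\psi_0$ with $\psi_0$ in the support of $\bP$. In \S\,\ref{sec.random} we construct a measure $\bP_r$ which depends only on $X$ and $r$. The exceptional null sets below depend on $\mu$ and $\tau_0$.

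\subsection{Mixing}

Chacon \cite{Cha} obtained weak mixing by a measurable change of velocity. Kochergin \cite{Koc73} proved that every aperiodic ergodic flow has a mixing time change, which is smooth along the orbits and can be chosen continuous when the flow is continuous. In the other direction, Kolmogorov's work \cite{Kol} shows that smooth time changes of Diophantine linear flows on tori are conjugate to linear flows. Special flows over circle rotations with a roof of bounded variation are never mixing \cite{Koc72}.

More regular mixing time changes have been built for particular flows. Kochergin \cite{Koc02,Koc04} found H\"older and almost Lipschitz ones on $\bT^2$, and Fayad \cite{Fay} found analytic ones for certain Liouville flows on $\bT^3$. Avila-Forni-Ulcigrai \cite{AFU} and Avila-Forni-Ravotti-Ulcigrai \cite{AFRU} treated nilflows. These constructions use the arithmetic or algebraic structure of the flow. For a general flow, as far as we know, no positive H\"older exponent was available.

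\begin{theorema}\label{main.mixing}
If $\mu$ is ergodic and $\delta(\mu)>2r$, then $(\varphi^\tau,\mu_\tau)$ is $\bP_r$-almost surely mixing.
\end{theorema}

\subsection{Lebesgue spectrum}

In the measurable category, de la Rue \cite{dlR} showed that every aperiodic ergodic transformation induces one with Lebesgue maximal spectral type, and Abdedou-Fayad-Thouvenot \cite{AFT} obtained infinite multiplicity. In the smooth category, Lebesgue spectrum is known for time changes of horocycle flows \cite{FU,FFK}, for some flows on $\bT^2$ with a degenerate singularity \cite{FFK}, and for some analytic time changes of linear flows \cite{AFK}. Halving the smoothness in Theorem~\ref{main.mixing} gives it for all flows.

\begin{theorema}\label{main.lebesgue}
If $\mu$ is ergodic and $\delta(\mu)>4r$, then $(\varphi^\tau,\mu_\tau)$ has $\bP_r$-almost surely countable Lebesgue spectrum.
\end{theorema}

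\subsection{The Kolmogorov property}

A flow is a {\it $K$-flow} if its Pinsker algebra, the largest factor of zero entropy, is trivial. This agrees with the classical definition \cite{Rud}. Ornstein-Smorodinsky proved that an ergodic flow of positive entropy can be time changed into a $K$-flow \cite{OS77}, and that the speed can be taken continuous \cite{OS78}.

An ergodic measure with $\mu(\Sing(X))=0$ is {\it hyperbolic} if the flow direction is its only direction of zero Lyapunov exponent. For a measure of positive entropy, let $\delta^u(\mu)$ and $\delta^s(\mu)$ be the dimensions of its conditional measures on strong unstable and strong stable manifolds. Both are positive \cite{LY}.

\begin{theorema}\label{main.K}
Let $\mu$ be ergodic, and assume one of the following:
\begin{enumerate}
\item $\mu$ is hyperbolic and $\delta(\mu)>2r$;
\item $\mu$ has positive entrop and $\max\{\delta^u(\mu),\delta^s(\mu)\}>2r$.
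\end{enumerate}
Then $(\varphi^\tau,\mu_\tau)$ is $\bP_r$-almost surely a $K$-flow.
\end{theorema}

No product structure is assumed on $\mu$. Theorem~\ref{thm.volume} follows from Theorems~\ref{main.mixing}, \ref{main.lebesgue} and \ref{main.K}\,(2). Indeed, the unstable conditional measures of a volume of positive entropy are absolutely continuous, so $\delta^u\ge1$.

\subsection{Optimality}

A time change is {\it trivial} for $\mu$ if it is measurably isomorphic to $(\varphi,\mu)$ run at a constant speed. A trivial time change of a suspension with constant roof is not weakly mixing.

\begin{theorema}\label{main.sharp}
Let $d\ge3$, let $\varphi$ be the suspension with roof $1$ of a hyperbolic automorphism of $\bT^{d-1}$, and let $\varepsilon>0$.
\begin{enumerate}
\item Let $r>(d-1)/2$, and let $\bP$ be any compactly supported Borel probability measure on $C^r(M)$. There is an ergodic measure $\mu$ of positive entropy with $\delta(\mu)>d-1-\varepsilon$ such that $\varphi^{\tau_0+\psi}$ is trivial for $\mu$, for $\bP$-almost every $\psi$ and every constant $\tau_0>-\min\psi$.
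\item Let $r>d-1$. There is an ergodic measure $\mu$ of positive entropy with $\delta(\mu)>d-1-\varepsilon$ for which every $C^r$ time change is trivial.
\end{enumerate}
\end{theorema}

By Item (1), the factor $2$ in Theorems~\ref{main.mixing} and \ref{main.K}\,(1) cannot be lowered in any dimension $d\ge3$, whatever measure independent of $\mu$ replaces $\bP_r$. By Item (2), the theorem of Ornstein-Smorodinsky has no $C^\infty$ version.

Two points are not decided here. We do not know whether the factor $4$ in Theorem~\ref{main.lebesgue} is optimal. We also do not know whether a time change tailored to a given measure can always do better than Theorem~\ref{main.mixing}. For volume, the gain would be at most a factor $2$. Indeed, for a badly approximable linear flow on $\bT^d$ and $r>d-1$, Fourier series solve the cohomological equation in $L^2$, so every $C^r$ time change is trivial.

\subsection{Plan of the proof}

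We divide a transverse section into cells of size $\rho$, for every dyadic $\rho$, and give each cell an independent random delay of size about $\rho^r$. Two independent orbits, followed for $N$ returns, visit mostly different cells when $N\rho^{\delta}\ll1$. The cells visited by only one of them delay it by at least about $\rho^r\sqrt N$. If $\delta>2r$, there is a scale at which the first quantity is small and the second is large. The two orbits are then decoupled (Proposition~\ref{pro.decouple}), whatever the return map is.

High moments of correlations give mixing, and a second moment of the spectral densities gives Lebesgue spectrum. For the $K$ property we decouple two orbits that share their past. For hyperbolic measures such pairs are supplied by the symbolic coding of Li-Liu \cite{LL}, which allows singularities. Theorem~\ref{main.sharp} comes from a subshift of nearly full entropy on which a Hilbert-valued function has bounded centered Birkhoff sums.

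Several of these ideas have precedents. Random delays go back to Ornstein's mixing rank one maps \cite{Orn}. The moment method follows Kahane's treatment of random images of measures \cite{Kah}. Chulaevsky \cite{Chul} used multiscale random series over a fixed dynamical system for Schr\"odinger operators. Testing on coboundaries is taken from \cite{FU}, and detecting multiplicity through almost orthogonal cyclic vectors follows \cite{FFK}. Pairs that are independent over the past appear in \cite{BHR}, and nested families of words in \cite{Gri}.

\subsection{Outline}

The paper has four parts.

In Part~\ref{part.random}, we construct $\bP_r$ (\S\,\ref{sec.random}) and prove the decoupling estimates (\S\,\ref{sec.decouple}).

In Part~\ref{part.mixing}, we prove Theorem~\ref{main.mixing} (\S\,\ref{sec.mixing}) and Theorem~\ref{main.lebesgue} (\S\,\ref{sec.lebesgue}).

In Part~\ref{part.K}, we give a criterion for the $K$ property (\S\,\ref{sec.criterion}) and verify it in the two cases of Theorem~\ref{main.K} (\S\,\ref{sec.families}).

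In Part~\ref{part.sharp}, we construct the subshift (\S\,\ref{sec.subshift}) and prove Theorem~\ref{main.sharp} (\S\,\ref{sec.anosov}).

Four routine lemmas are proved in the appendix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\part{Random time changes}\label{part.random}

\section{Construction of the random time change}\label{sec.random}

In this section we define $\bP_r$ and pass to special flows. The letter $C$ stands for constants that may change from line to line.

\subsection{Flow boxes and the measure $\bP_r$}

Put $D=d-1$, $Y=[-2,2]^D$ and $Y_0=[-1,1]^D$, and measure distances in $Y$ by the maximum norm. A {\it flow box} is a smooth embedding $\Phi$ of a neighborhood of $Y\times[0,3c]$ into $M$, for some $c>0$, which sends the vertical unit field to $X$. Its {\it core} is the image of the interior of $Y_0\times[0,3c]$. Fix countably many flow boxes whose cores cover $M\setminus\Sing(X)$.

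Fix a nonnegative $b\in C_c^\infty((-1,1)^D)$ with $b\ge1$ on $[-\frac12,\frac12]^D$. For $k\ge1$ and $q\in Y_0\cap2^{-k}\bZ^D$, let $b_{k,q}(y)=b(2^k(y-q))$. Given a flow box, choose $b_0\in C_c^\infty((c,2c))$ of integral $1$ and a constant $c_\Phi>0$. Define
\begin{equation}\label{eq.series}
g=\sum_{k\ge1}\varepsilon_k\sum_q\theta_{k,q}\,b_{k,q},\qquad
\varepsilon_k=c_\Phi\,k^{-2}2^{-kr},\qquad
\psi_\Phi(\Phi(y,s))=b_0(s)g(y),
\end{equation}
and extend $\psi_\Phi$ by zero. The coefficients $\theta_{k,q}$ of all the boxes are independent random variables with a common $C^\infty$ density supported in $[-1,1]$.

We call the part of $\psi_\Phi$ with a given $k$ its {\it $k$-th layer}. The supports of the $b_{k,q}$ have bounded overlap for fixed $k$, so the $k$-th layer has $C^r$ norm at most $Ck^{-2}$. Choose the $c_\Phi$ so small that $\sum_\Phi\sup_\theta\|\psi_\Phi\|_{C^r}<\infty$. Let $\bP_r$ be the law of $\psi=\sum_\Phi\psi_\Phi$. Its support is compact, because $\psi$ depends continuously on a point of a compact cube.

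\subsection{Special flow representation}\label{subsec.special}

In Parts~\ref{part.random}--\ref{part.K} we fix $\tau_0\in C^r(M)$ and an ergodic measure $\mu$ carried neither by a singularity nor by a closed orbit. Each of the hypotheses of Theorems~\ref{main.mixing}--\ref{main.K} implies this condition on $\mu$. Write $\tau=\tau_0+\psi$.

Choose a box whose core has positive measure and call it {\it active}. From now on $\Phi$, $c$, $g$ and $\theta_{k,q}$ refer to this box. Let $\tau^{<k_0}$ be $\tau$ with the layers $k\ge k_0$ of the active box deleted. Let $\omega(k_0)>0$ be the largest possible uniform norm of the sum of these layers. Since $\omega(k_0)\to0$, the event $\{\tau>0\}$ is the union over $k_0$ of the events
\[
\{\min\tau^{<k_0}\ge2\omega(k_0)\}.
\]
It therefore suffices to fix one of these events, of positive probability, and to condition on it. We denote the resulting expectation by $\bE$. The coefficients $\theta_{k,q}$ with $k\ge k_0$ keep their law and remain independent of all the others. There is a constant $\Lambda\ge1$ such that $\Lambda^{-1}\le\tau\le\Lambda$ and $\|\tau\|_{C^r}\le\Lambda$.

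Identify $Y$ with $\Phi(Y\times\{0\})$. In the box, $\mu$ is a constant multiple of $\nu\times\Leb$, where $\nu$ is a probability measure on $Y$ with $\nu(Y_0)>0$. Hence $\nu$ has lower pointwise dimension $\delta(\mu)$ at almost every point of $Y_0$.

The first return map $T$ to $Y$ is an ergodic automorphism of $(Y,\nu)$. The measure $\nu$ has no atoms, and almost no point is periodic. The return time $R$ satisfies $R>3c$ and $\bar R:=\int R\,d\nu<\infty$. The map $(y,s)\mapsto\varphi^\tau_s(y)$ identifies $(\varphi^\tau,\mu_\tau)$ with the special flow over $T$ under the roof
\begin{equation}\label{eq.roof}
f(y)=\int_0^{R(y)}\tau(\varphi_sy)\,ds=f^*(y)+g(y),
\end{equation}
where $f^*$ does not depend on the coefficients of the active box. With $c_0:=c/\Lambda$ we have $c_0\le f\le\Lambda R$. Birkhoff sums are written $f_n$ and $R_n$, with $f_{-n}=-f_n\circ T^{-n}$.

\subsection{Test functions}

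For a bounded real Borel function $a$ on $Y$ and a real $u\in C_c^\infty((0,c_0))$, let $a\otimes u$ be the function $(y,s)\mapsto a(y)u(s)$ on the special flow. Then
\begin{equation}\label{eq.unfold}
(a\otimes u)(\varphi^\tau_ty)=\sum_{n\in\bZ}a(T^ny)\,u(t-f_n(y)).
\end{equation}
At most one term is nonzero. So this expression is bounded and Lipschitz in $t$, uniformly in $y$ and $\tau$. Fix an approximate identity $w_l\in C_c^\infty((0,c_0))$, $l\ge1$, at the point $c_0/2$.

\begin{lem}\label{lem.total}
Let $A\ge1$ be an integer and let $\cD$ be a countable family of bounded functions with dense span in $L^2(\nu)$. The translates under $\varphi^\tau$ of the functions $a\otimes w_l^{(A)}$, with $a\in\cD$ and $l\ge1$, span a dense subspace of the space $L^2_0(\mu_\tau)$ of functions of mean zero.
\end{lem}

Here $w_l^{(A)}$ is the $A$-th derivative. The proof is in the appendix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
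\section{Decoupling of orbits}\label{sec.decouple}

In this section we fix a number $\gamma>2r$ and put $\beta=\frac14(1-2r/\gamma)>0$. To a number of returns $N$ we attach the layer $k(N)=\lceil\gamma^{-1}\log_2N\rceil$ and the scale $\rho_N=2^{-k(N)}$. For large $N$,
\begin{equation}\label{eq.scales}
k(N)\ge k_0,\qquad \rho_N\le N^{-1/\gamma},\qquad N\varepsilon_{k(N)}^2\ge N^{2\beta}.
\end{equation}

\subsection{Separated orbits}

We use the following estimate, which is proved in the appendix.

\begin{lem}\label{lem.char}
For every $A\ge1$ there is $C$ such that every finite real combination $Z=\sum\alpha_q\theta_{k,q}$ with $k\ge k_0$ and $\sum\alpha_q^2\ge\sigma^2$ satisfies $|\bE\,e^{i\xi Z}|\le C(1+\sigma|\xi|)^{-A}$ for all $\xi\in\bR$.
\end{lem}

\begin{dfn}
A point $y\in Y$ is {\rm $(N,\zeta)$-separated} from a set $S\subset Y$ if at least $\zeta N$ of the indices $0\le i<N$ satisfy $T^iy\in Y_0$ and $\dist(T^iy,S)>2\rho_N$.
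\end{dfn}

\begin{pro}\label{pro.decouple}
Let $\zeta>0$, let $A\ge1$ be an integer, and let $u=w^{(A)}$ with $w\in C_c^\infty((0,c_0))$. There is $C$ such that the following holds for all large $N$. If $y$ is $(N,\zeta)$-separated from $S$, then there is a $\sigma$-algebra $\cF$, generated by all the coefficients except some in layer $k(N)$ of the active box, such that:
\begin{enumerate}
\item $f(z)$ is $\cF$-measurable for every $z\in S$;
\item $\big|\bE[e^{i\xi f_n(y)}\mid\cF]\big|\le C(1+N^\beta|\xi|)^{-A-2}$ for all $n\ge N$ and $\xi\in\bR$;
\item $\big|\bE[u(t-f_n(y))\mid\cF]\big|\le CN^{-\beta A}$ for all $n\ge N$ and every real $\cF$-measurable $t$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $k=k(N)$. For each index $i$ in the definition of separation, choose a grid point $q_i$ with $|T^iy-q_i|\le\rho_N/2$. Then $b_{k,q_i}(T^iy)\ge1$, and $b_{k,q_i}$ vanishes on $S$. Let $Q$ be the set of these grid points. Let $\cF$ be generated by all coefficients other than the $\theta_{k,q}$ with $q\in Q$. Item (1) follows from \eqref{eq.series} and \eqref{eq.roof}.

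For $n\ge N$, the sum $f_n(y)$ is an $\cF$-measurable variable plus $\sum_{q\in Q}\alpha_q\theta_{k,q}$, where
\[
\alpha_q=\varepsilon_k\sum_{0\le i<n}b_{k,q}(T^iy)\ge\varepsilon_k\,\#\{i:q_i=q\}.
\]
Thus $\sum\alpha_q^2\ge\varepsilon_k^2\,\zeta N\ge\zeta N^{2\beta}$, and Item (2) follows from Lemma~\ref{lem.char}.

The Fourier transform $\hat u(\xi)=\int u(s)e^{-i\xi s}ds$ satisfies $|\hat u(\xi)|\le C|\xi|^A$. By Fourier inversion and Item (2), the left side in Item (3) is at most
\[
C\int_{\bR}|\xi|^A(1+N^\beta|\xi|)^{-A-2}\,d\xi\le CN^{-\beta(A+1)}.\qedhere
\]
\end{proof}

Fix an integer $L\ge10\Lambda\bar R/c_0$; note that $L\ge2$. Define
\[
O_N(y)=\{T^jy:0\le j\le LN\},\qquad N(t)=\lfloor t/(4\Lambda\bar R)\rfloor .
\]

\begin{cor}\label{cor.decouple}
Let $\zeta>0$, and let $F=a\otimes w^{(A)}$ with $\beta A\ge4$. There is $C$ such that the following holds for all large $t$, with $N=N(t)$. Suppose that $R_N(y)\le2N\bar R$ and that $y$ is $(N,\zeta)$-separated from $S$. Let $\cF$ be given by Proposition~\ref{pro.decouple}, and let $t'$ be $\cF$-measurable with $|t'-t|\le t/4$. Then
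\[
\big|\bE[F(\varphi^\tau_{t'}y)\mid\cF]\big|\le Ct^{-3}.
\]
Moreover, $F(\varphi^\tau_{t'}z)$ is $\cF$-measurable whenever $O_N(z)\subset S$.
\end{cor}

\begin{proof}
A nonzero term of \eqref{eq.unfold} at time $t'$ has $t/2<t'-c_0<f_n<t'$. Since $f\ge c_0$, this gives $0<n\le5t/(4c_0)\le LN$, which proves the last assertion. At the point $y$ we also have $f_N(y)\le2\Lambda N\bar R\le t/2$, so $n>N$. Summing Proposition~\ref{pro.decouple}\,(3) over $N<n\le LN$ gives the bound $CN^{1-\beta A}$.
\end{proof}

\subsection{Independent orbits}\label{subsec.independent}

Assume now that $\gamma<\delta'<\delta(\mu)$, and put $\eta=\delta'/\gamma-1>0$. For $\rho_0$ small, the set $E$ of points $y\in Y_0$ with $\nu(B(y,\rho))\le\rho^{\delta'}$ for all $\rho\le\rho_0$ has positive measure. Any ball that meets $E$ lies in a ball of twice the radius centered in $E$. Therefore
\begin{equation}\label{eq.frostman}
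\nu(E\cap B(z,\rho))\le C\rho^{\delta'}\qquad\text{for all }z\in Y,\ \rho>0 .
\end{equation}
For $m\ge1$ define
\[
Y_m=\big\{y:\ R_n(y)\le2n\bar R\ \text{ and }\ \#\{0\le i<n:T^iy\in E\}\ge\tfrac12\nu(E)n\ \text{ for all }n\ge m\big\}.
\]
By the ergodic theorem, $\nu(Y_m)\to1$. Let $\cD$ consist of the indicator functions of the sets $B\cap Y_m$, where $m\ge1$ and $B$ belongs to a fixed countable algebra generating the Borel sets. Its span is dense in $L^2(\nu)$.

Given integers $p,N\ge1$, write $y\prec y'$ if at least $\nu(E)N/(8p)$ of the indices $0\le i<N$ satisfy $T^iy\in E$ and $\dist(T^iy,O_N(y'))\le2\rho_N$.

\begin{lem}\label{lem.shadow}
For each $p$ there is $C$ such that the following holds for all $N$:
\begin{enumerate}
\item $\nu\{y:y\prec y'\}\le CN^{-\eta}$ for every $y'$;
\item if $y\in Y_m$ with $m\le N$, and $y\not\prec y_j$ for each of at most $2p$ points $y_j$, then $y$ is $(N,\nu(E)/4)$-separated from $\bigcup_jO_N(y_j)$.
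\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq.frostman}, the part of $E$ within $2\rho_N$ of $O_N(y')$ has measure at most $CN\rho_N^{\delta'}\le CN^{-\eta}$. Since $T$ preserves $\nu$, the mean number of visits to this set in $N$ steps is at most $CN^{1-\eta}$. Markov's inequality gives Item (1).

In Item (2), the orbit of $y$ makes at least $\nu(E)N/2$ visits to $E$. At most $2p\cdot\nu(E)N/(8p)$ of them are within $2\rho_N$ of the union.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\part{Mixing and spectrum}\label{part.mixing}

\section{Mixing}\label{sec.mixing}

In this section we assume $\delta(\mu)>2r$ and choose $2r<\gamma<\delta'<\delta(\mu)$. Fix integers $A$ and $p$ with $\beta A\ge4$ and $\eta p\ge3$.

\begin{pro}\label{pro.moment}
Let $F=a\otimes w_l^{(A)}$ with $a\in\cD$, let $a'\in\cD$, and put
\[
I(t)=\int a'(y)\,F(\varphi^\tau_ty)\,d\nu(y).
\]
Then $\bE\,I(t)^{2p}\le Ct^{-3}$ for all large $t$.
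\end{pro}

\begin{proof}
Let $a'$ vanish outside $Y_m$, and let $N=N(t)\ge m$. By Fubini's theorem,
\[
\bE\,I(t)^{2p}\le\int_{Y_m^{2p}}\Big|\bE\prod_{i=1}^{2p}F(\varphi^\tau_ty_i)\Big|\,d\nu(y_1)\cdots d\nu(y_{2p}).
\]
The integrand is bounded. We split the domain into two parts.

Suppose first that some $i$ satisfies $y_i\not\prec y_j$ for all $j\ne i$. By Lemma~\ref{lem.shadow}\,(2), Corollary~\ref{cor.decouple} applies with $y=y_i$ and $S=\bigcup_{j\ne i}O_N(y_j)$. The factors with $j\ne i$ are $\cF$-measurable, so the integrand is at most $Ct^{-3}$.

On the rest of the domain there is a map $\pi$ of $\{1,\dots,2p\}$ into itself, without fixed points, such that $y_i\prec y_{\pi(i)}$ for all $i$. Fix $\pi$ and draw the arrows $i\to\pi(i)$. The cycles of this graph are disjoint and have length at least $2$, so there are at most $p$ of them. Deleting one arrow from each cycle leaves an acyclic graph with at least $p$ arrows.

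As long as arrows remain, some vertex has an outgoing arrow and no incoming one. Integrate in the corresponding variable using Lemma~\ref{lem.shadow}\,(1), and delete its arrow. It follows that the second part of the domain has measure at most $(2p)^{2p}(CN^{-\eta})^p\le Ct^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.mixing}]
By Proposition~\ref{pro.moment}, almost surely $\int_0^\infty I(t)^{2p}dt<\infty$ for all $a,a'\in\cD$ and $l\ge1$. Since $I$ is Lipschitz, $I(t)\to0$ as $t\to+\infty$. For every $u\in C_c^\infty((0,c_0))$, the inner product of $F\circ\varphi^\tau_t$ with $a'\otimes u$ is a constant multiple of $\int u(s)I(t+s)\,ds$, so it tends to $0$. The same is true for any translates of the two functions. By Lemma~\ref{lem.total}, all correlations in $L^2_0(\mu_\tau)$ tend to $0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lebesgue spectrum}\label{sec.lebesgue}

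In this section we assume $\delta(\mu)>4r$ and choose $4r<2\gamma<\delta'<\delta(\mu)$. Then $\eta>1$. Inner products on the special flow are taken with respect to $\nu\times\Leb$, without normalization.

\subsection{Absolute continuity}

For bounded real functions $a,a'$ on $Y$, define
\[
c_n[a,a'](\xi)=\int a(T^ny)\,a'(y)\,e^{-i\xi f_n(y)}\,d\nu(y).
\]
Note that $c_{-n}[a,a']=\overline{c_n[a',a]}$.

\begin{pro}\label{pro.block}
Let $m\ge1$ and let $J\subset\bR\setminus\{0\}$ be a compact interval. There is $C$ such that, for all large $N$ and all $a,a'$ bounded by $1$ and vanishing outside $Y_m$,
\[
\bE\,\Big\|\sum_{N\le n<2N}c_n[a,a']\Big\|^2_{L^2(J)}\le CN^{1-\eta}.
\]
\end{pro}

\begin{proof}
Take a nonnegative $\chi\in C_c^\infty(\bR\setminus\{0\})$ with $\chi\ge1$ on $J$. The left side is at most
\[
\iint_{Y_m\times Y_m}\ \sum_{N\le n,n'<2N}\big|\bE\,\hat\chi\big(f_n(y)-f_{n'}(y')\big)\big|\,d\nu(y)\,d\nu(y').
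\]
We use the relation $\prec$ with $p=1$, and we choose $A$ with $\beta A\ge1+\eta$.

If $y\not\prec y'$, apply Proposition~\ref{pro.decouple} with $S=O_N(y')$. Then $f_{n'}(y')$ is $\cF$-measurable. Since $\chi$ vanishes near $0$, Item (2) of that proposition bounds each term by $CN^{-\beta A}$. The double sum is at most $CN^{1-\eta}$.

The pairs with $y\prec y'$ have measure at most $CN^{-\eta}$. For every $\tau$, the numbers $f_{n'}(y')$ are $c_0$-separated, and $\hat\chi$ decays rapidly. Hence $\sum_{n'}|\hat\chi(f_n(y)-f_{n'}(y'))|\le C$ for each $n$, and the double sum is at most $CN$. These pairs also contribute at most $CN^{1-\eta}$.
\end{proof}

For such $a,a'$, summing over dyadic $N$ shows that almost surely the limit
\[
\Gamma[a,a']=\lim_{j\to\infty}\sum_{|n|<2^j}c_n[a,a']
\]
exists in $L^2_{\rm loc}(\bR\setminus\{0\})$. Moreover, for large dyadic $N$ and uniformly in $a,a'$,
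\begin{equation}\label{eq.tail}
\bE\,\Big\|\Gamma[a,a']-\sum_{|n|<N}c_n[a,a']\Big\|_{L^2(J)}\le CN^{(1-\eta)/2}.
\end{equation}

Let $v(t)=\int u(s+t)u(s)\,ds$, so that $\hat v=|\hat u|^2$. By \eqref{eq.unfold},
\begin{align*}
\langle(a\otimes u)\circ\varphi^\tau_t,\ a'\otimes u\rangle
&=\sum_n\int a(T^ny)\,a'(y)\,v(t-f_n(y))\,d\nu(y)\\
&=\sum_n\frac1{2\pi}\int e^{i\xi t}\,|\hat u(\xi)|^2\,c_n[a,a'](\xi)\,d\xi .
\end{align*}
Since $f\ge c_0$, the partial sums are uniformly bounded and converge locally uniformly in $t$. Hence they converge as tempered distributions. Taking Fourier transforms, we find that on $\bR\setminus\{0\}$ the spectral measure of the pair $(a\otimes u,a'\otimes u)$ is
\begin{equation}\label{eq.density}
\frac1{2\pi}\,|\hat u(\xi)|^2\,\Gamma[a,a'](\xi)\,d\xi .
\end{equation}

\begin{cor}\label{cor.ac}
Almost surely, the spectrum of $\varphi^\tau$ on $L^2_0(\mu_\tau)$ is absolutely continuous.
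\end{cor}

\begin{proof}
By ergodicity, the spectral measure of a function of mean zero has no atom at $0$. By \eqref{eq.density}, the functions $a\otimes w_l'$ with $a\in\cD$ therefore have absolutely continuous spectral measures. The vectors with this property form a closed invariant subspace, so Lemma~\ref{lem.total} applies.
\end{proof}

\subsection{Infinite multiplicity}

Fix $m$ with $\nu(Y_m)>0$ and a compact interval $J\subset\bR\setminus\{0\}$.

\begin{lem}\label{lem.gram}
For every integer $\ell\ge1$ and every $\varepsilon>0$ there are real functions $a_1,\dots,a_\ell$, independent of $\tau$, with $|a_i|=\mathbf 1_{Y_m}$ and
\[
\sum_{i,j}\bE\,\big\|\Gamma[a_i,a_j]-\nu(Y_m)\mathbf 1_{i=j}\big\|_{L^2(J)}\le\varepsilon .
\]
\end{lem}

\begin{proof}
By \eqref{eq.tail}, there is a dyadic $N$ such that the terms with $|n|\ge N$ contribute at most $\varepsilon/2$, whatever the $a_i$ are. Also $c_0[a_i,a_i]=\nu(Y_m)$. It remains to make the finitely many other terms with $|n|<N$ small.

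Partition $Y_m$ into finitely many Borel sets of small diameter. Give each $a_i$ a constant value $\pm1$ on each atom, by independent fair choices. Expand $|c_n[a_i,a_j](\xi)|^2$ as an integral over pairs $(y,y')$ and average over the signs. The product
\[
a_i(T^ny)\,a_j(y)\,a_i(T^ny')\,a_j(y')
\]
has mean zero unless the sign defining $a_j(y)$ occurs in another factor. As $(n,i)\ne(0,j)$, this requires one of the following:
\begin{itemize}
\item $n\ne0$ and $T^ny$ lies in the atom of $y$;
\item $y'$ or $T^ny'$ lies in the atom of $y$.
\end{itemize}
The measure of these pairs tends to $0$ with the diameters, because almost no point is periodic and $\nu$ has no atoms. This bound does not depend on $\tau$ or $\xi$. For a fine enough partition, some choice of signs makes the remaining contribution at most $\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.lebesgue}]
By Corollary~\ref{cor.ac}, almost surely $L^2_0(\mu_\tau)$ is a direct integral $\int^\oplus H_\xi\,d\xi$ on which the flow acts by $e^{i\xi t}$. We must show that $\dim H_\xi=\infty$ for Lebesgue-almost every $\xi$.

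Fix $\ell$ and $J$, and apply Lemma~\ref{lem.gram} with $\varepsilon=2^{-n}$ for every $n\ge1$. Almost surely, for almost every $\xi\in J$, the resulting matrices $(\Gamma[a_i,a_j](\xi))_{i,j}$ converge to $\nu(Y_m)\,{\rm Id}$ as $n\to\infty$. In particular they are eventually invertible.

Take $u=w_1'$, whose Fourier transform has isolated zeros. By \eqref{eq.density}, these matrices are, up to a positive factor, the Gram matrices of the components of $a_1\otimes u,\dots,a_\ell\otimes u$ in $H_\xi$. Hence $\dim H_\xi\ge\ell$ for almost every $\xi\in J$. Countably many choices of $\ell$ and $J$ finish the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\part{The Kolmogorov property}\label{part.K}

\section{A criterion for the $K$ property}\label{sec.criterion}

In this section we reduce Theorem~\ref{main.K} to the existence of pairs of orbits that share their past and are separated in the future.

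\subsection{Unstable families}

Let $(\Omega,\mathbf P)$ be a standard probability space, $\cG$ a sub-$\sigma$-algebra, and $x:\Omega\to M$ a measurable map. We write $x,x'$ for two copies of $x$ that are conditionally independent given $\cG$. Expectation over such copies is denoted by $\mathbf E$. The random time change is independent of them.

\begin{dfn}
These data form an {\rm unstable family of dimension $\delta_*>0$} if:
\begin{enumerate}[label={\rm(U\arabic*)}]
\item $\mathbf P(x\in Z)=0$ for every $\varphi$-invariant set $Z$ with $\mu(Z)=0$;
\item almost surely there is $s\in\bR$ such that $\dist(\varphi_{-t}x,\varphi_{s-t}x')\to0$ exponentially fast as $t\to+\infty$;
\item for all $0<\gamma_1<\delta_*$ and $L\ge1$, in probability as $t\to+\infty$,
\[
\frac1t\,\Leb\big\{s\in[0,t]:\ \dist\big(\varphi_sx,\ \varphi_{[0,Lt]}x'\big)\le t^{-1/\gamma_1}\big\}\longrightarrow0 .
\]
\end{enumerate}
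\end{dfn}

A point that is recurrent in the past and not periodic cannot be backward asymptotic to another point of its own orbit. So the number $s$ in (U2) is almost surely unique, and hence measurable. The next two lemmas are proved in the appendix.

\begin{lem}\label{lem.delta}
If $z,z'\in M$ satisfy the condition in {\rm(U2)}, there is a bounded linear functional $\tau\mapsto\Delta^\tau(z,z')$ on $C^r(M)$ such that, for every positive $\tau$, the distance between $\varphi^\tau_{-t}z$ and $\varphi^\tau_{\Delta^\tau(z,z')-t}z'$ tends to $0$ exponentially fast as $t\to+\infty$.
\end{lem}

\begin{lem}\label{lem.pinsker}
Let $\tau\in C^r(M)$ be positive and let $\Pi$ be the Pinsker algebra of $(\varphi^\tau,\mu_\tau)$. A dense subspace of $L^2(\Pi)$ is spanned by bounded real Borel functions $\Psi$ with the following property. For $\mu$-almost every $z$, we have $\Psi(z')=\Psi(z)$ for every $z'$ such that $\dist(\varphi^\tau_{-t}z,\varphi^\tau_{-t}z')\to0$ exponentially fast.
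\end{lem}

\subsection{Triviality of the Pinsker algebra}

\begin{pro}\label{pro.K}
If $\mu$ has an unstable family of dimension $\delta_*>2r$, then $(\varphi^\tau,\mu_\tau)$ is almost surely a $K$-flow.
\end{pro}

\begin{proof}
Choose $2r<\gamma<\gamma_1<\delta_*$, an integer $A$ with $\beta A\ge4$, and any family $\cD$ as in Lemma~\ref{lem.total}. Let $F=a\otimes w_l^{(A)}$ with $a\in\cD$.

Take three conditionally independent copies $\omega^0,\omega,\omega'$ of a point of $\Omega$, with images $x^0,x,x'$. Let $y^0,y,y'$ be the first points of $Y$ on their forward orbits. Put $\Delta=\Delta^\tau(y^0,y)$ and $\Delta'=\Delta^\tau(y^0,y')$. Given $\omega^0$, the other two copies are independent and have the same law. Therefore
\begin{equation}\label{eq.V}
V(t):=\mathbf E\big[F(\varphi^\tau_{t+\Delta}y)\,F(\varphi^\tau_{t+\Delta'}y')\big]
=\mathbf E\Big[\big(\mathbf E[F(\varphi^\tau_{t+\Delta}y)\mid\omega^0]\big)^2\Big].
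\end{equation}

\noindent Step 1: With $\mathbf P$-probability tending to $1$ as $N\to\infty$, the point $y$ is $(N,\nu(Y_0)/4)$-separated from $O_N(y')$, and $R_N(y)\le2N\bar R$.

\smallskip
By (U1) and the ergodic theorem, almost surely for large $N$ we have $R_N(y)\le2N\bar R$ and $R_{LN}(y')\le2LN\bar R$. Also, at least $\nu(Y_0)N/2$ of the points $T^iy$ with $0\le i<N$ lie in $Y_0$.

Put $t_N=3N\bar R$. Each $0\le i<N$ with $\dist(T^iy,O_N(y'))\le2\rho_N$ gives an interval of length $c$ of times $s\in[0,t_N]$ at which
\[
\dist\big(\varphi_sx,\ \varphi_{[0,Lt_N]}x'\big)\le C\rho_N\le t_N^{-1/\gamma_1}.
\]
These intervals are disjoint. By (U3), the number of such $i$ is $o(N)$ in probability.

\medskip
\noindent Step 2: $\bE\,V(t)\to0$ as $t\to+\infty$.

\smallskip
Fix the three copies, and suppose that the conclusion of Step 1 holds for $N=N(t)$. Let $\cF$ be given by Proposition~\ref{pro.decouple} for $y$ and $S=O_N(y')$.

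Let $\tilde\Delta,\tilde\Delta'$ be the values of the two functionals at the function obtained from $\tau$ by deleting layer $k(N)$ of the active box. They are $\cF$-measurable. By Lemma~\ref{lem.delta} they are bounded, and they differ from $\Delta,\Delta'$ by $O(k(N)^{-2})$, with constants depending only on the three copies. Since $F$ is Lipschitz along the flow, Corollary~\ref{cor.decouple} gives, for large $t$,
\[
\big|\bE\big[F(\varphi^\tau_{t+\Delta}y)\,F(\varphi^\tau_{t+\Delta'}y')\big]\big|\le O(k(N)^{-2})+Ct^{-3}.
\]
The left side is uniformly bounded and, by Step 1, tends to $0$ in $\mathbf P$-probability. Fubini's theorem gives $\bE\,V(t)\to0$.

\medskip
\noindent Step 3: Conclusion.

\smallskip
Since $V\ge0$, Fatou's lemma shows that almost surely
\begin{equation}\label{eq.liminf}
\liminf_{n\to\infty}\frac1n\int_0^nV(t)\,dt=0
\end{equation}
for each of the countably many functions $F$. Fix such a $\tau$, and let $\Psi$ be as in Lemma~\ref{lem.pinsker}.

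Consider the points whose orbit lies, for almost every time, in the full measure set given by that lemma. They form an invariant set of full measure, which contains $y^0$ almost surely by (U1). Hence $\Psi(\varphi^\tau_{t+\Delta}y)=\Psi(\varphi^\tau_ty^0)$ for almost every $t$. By (U1), the ergodic theorem and bounded convergence,
\[
\int F\Psi\,d\mu_\tau=\lim_{n\to\infty}\frac1n\int_0^n\mathbf E\big[F(\varphi^\tau_{t+\Delta}y)\,\Psi(\varphi^\tau_ty^0)\big]\,dt .
\]
By \eqref{eq.V}, the integrand is at most $\sup|\Psi|\cdot V(t)^{1/2}$ in absolute value. The Cauchy-Schwarz inequality and \eqref{eq.liminf} give $\int F\Psi\,d\mu_\tau=0$.

Thus every $F$ is orthogonal to the invariant subspace $L^2(\Pi)$. By Lemma~\ref{lem.total}, $\Pi$ is trivial.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of unstable families}\label{sec.families}

In this section we verify the hypothesis of Proposition~\ref{pro.K} in the two cases of Theorem~\ref{main.K}.

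\subsection{Measures of positive entropy}

Assume that $\mu$ has positive entropy. Choose $t_0>0$ such that $G=\varphi_{t_0}$ is ergodic; only countably many values are excluded. We recall the following facts from Pesin theory \cite{LS,LY}.

For almost every $z$, the points exponentially backward asymptotic to $z$ form an injectively immersed submanifold $W^u(z)$. It is tangent at $z$ to the sum of the Oseledets spaces with positive exponent. There is a measurable partition $\cU$ such that $G^{-1}\cU$ refines $\cU$, and such that almost every atom $\cU(z)$ is a bounded subset of $W^u(z)$ for the intrinsic distance $\dist^u$. Its conditional measures $\mu^u_z$ satisfy
\[
\lim_{\rho\to0}\frac{\log\mu^u_z\{z':\dist^u(z,z')\le\rho\}}{\log\rho}=\delta^u(\mu)\qquad\text{for almost every }z .
\]

\begin{pro}\label{pro.general}
The space $(M,\mu)$, the $\sigma$-algebra of $\cU$ and the identity map form an unstable family of dimension $\delta^u(\mu)$.
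\end{pro}

\begin{proof}
Conditions (U1) and (U2) are immediate. To prove (U3), fix $\gamma_1<\delta'<\delta^u(\mu)$ and $\varepsilon>0$.

For almost every $z$, the vector $X(z)$ is not tangent to $W^u(z)$, and the orbit of $z$ meets $W^u(z)$ only at $z$. By compactness, the distance from a point $z'\in\cU(z)$ to the arc $\varphi_{[-t_0,t_0]}z$ is then at least a constant, depending on $z$, times $\dist^u(z,z')$. So there are $\rho_0>0$ and a set $E'$ with $\mu(E')>1-\varepsilon$ such that
\begin{equation}\label{eq.tube}
\mu^u_z\big\{z':\dist(z',\varphi_{[-t_0,t_0]}z)\le\rho\big\}\le\rho^{\delta'}\qquad\text{for all }z\in E',\ \rho\le\rho_0 .
\end{equation}

Let $\rho=t^{-1/\gamma_1}$, $s\in[0,t]$ and $i=\lfloor s/t_0\rfloor$. If $\varphi_sx$ is within $\rho$ of $\varphi_{[0,Lt]}x'$, then $G^ix$ lies in the $C\rho$-neighborhood $U$ of $\varphi_{[-t_0,Lt]}x'$.

Cut the latter arc into $O(t)$ pieces of duration at most $t_0$. If $z\in E'$ is within $C\rho$ of a piece, then the $C\rho$-neighborhood of that piece is within $O(\rho)$ of $\varphi_{[-t_0,t_0]}z$. By \eqref{eq.tube}, every conditional measure gives $E'\cap U$ mass $O(t\rho^{\delta'})$.

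Given $x'$, the law of $x$ is $\mu^u_{x'}$. Since $G^{-i}\cU$ refines $\cU$, the law of $G^ix$ given $x'$ is an average of conditional measures of $\cU$. Hence
\[
\mathbf P(G^ix\in U)\le\varepsilon+Ct^{1-\delta'/\gamma_1}.
\]
Integrating in $s$, and letting $t\to\infty$ and then $\varepsilon\to0$, we obtain (U3).
\end{proof}

\subsection{Hyperbolic measures}

We use the following part of the coding theorem of Li-Liu. It extends to flows with singularities a theorem of Buzzi-Crovisier-Lima \cite{BCL}; see also the independent work \cite{BCLLY}.

\begin{thm}{\rm\cite[Theorems A and 10.1]{LL}}\label{thm.coding}
Let $\mu$ be an ergodic hyperbolic measure. There are a two-sided Markov shift $(\Sigma,\sigma)$ on a countable alphabet, a H\"older roof $\hat R$ bounded away from $0$ and $\infty$, and a H\"older map $\pi:\Sigma\to M$ with $\varphi_{\hat R(\omega)}\pi(\omega)=\pi(\sigma\omega)$, such that:
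\begin{enumerate}
\item the factor map $(\omega,s)\mapsto\varphi_s\pi(\omega)$, $0\le s<\hat R(\omega)$, is finite-to-one on the set where $\omega$ has a symbol occurring infinitely often in the future and a symbol occurring infinitely often in the past;
\item $\mu$ is the image of the suspension of an ergodic $\sigma$-invariant probability measure $\hat\nu$.
\end{enumerate}
\end{thm}

Choose a symbol $v$ whose cylinder $\Omega=\{\omega_0=v\}$ has positive measure, and let $\mathbf P$ be the normalized restriction of $\hat\nu$ to it. Let $\sigma_v$ be the induced map and $\hat R_v$ the induced roof. A typical $\omega\in\Omega$ is a concatenation of first-return loops $(o_n)_{n\in\bZ}$ at $v$, where $o_0$ starts at time $0$. These loops form a stationary ergodic process.

\begin{lem}\label{lem.finite}
The random variable $o_0$ has finite entropy.
\end{lem}

\begin{proof}
Take $\ell$ distinct first-return loops of length $n$. Their independent uniform concatenations define an invariant measure whose suspension has entropy at least $(\log\ell)/(n\sup\hat R)$. Finite-to-one factor maps preserve entropy, so $\log\ell\le n\sup\hat R\cdot h_{\rm top}(\varphi)$. Thus the entropy of $o_0$ given its length is at most a constant times the mean length. The mean length is finite by Kac's lemma, and so the length itself also has finite entropy.
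\end{proof}

\begin{pro}\label{pro.hyperbolic}
If $\mu$ is hyperbolic and $\delta(\mu)>0$, then $(\Omega,\mathbf P)$, the $\sigma$-algebra $\cG$ generated by $(o_n)_{n<0}$ and the map $x=\pi$ form an unstable family of dimension $\delta(\mu)$.
\end{pro}

\begin{proof}
Condition (U1) follows from Theorem~\ref{thm.coding}\,(2). Two conditionally independent copies have the same past, so (U2) follows from the H\"older continuity of $\pi$ and $\hat R$.

To prove (U3), fix $\gamma_1<\delta'<\delta(\mu)$ and $\varepsilon>0$. Put $\rho=t^{-1/\gamma_1}$ and $\eta_1=\delta'/\gamma_1-1>0$. Choose a compact set $E'\subset M$ with $\mu(E')>1-\varepsilon$ on which $\mu(B(z,s))\le s^{1+\delta'}$ for all $s$ below a fixed radius. Choose $R_0$ with $\mathbf E[\hat R_v\mathbf 1_{\hat R_v>R_0}]\le\varepsilon$.

Let $Z=Z(x')$ be the set of points of $E'$ within $\rho$ of $\varphi_{[0,Lt]}x'$, and let $Z^j$ be its $j\rho$-neighborhood. The set $Z^2$ is covered by $O(t/\rho)$ balls of radius $6\rho$ centered in $E'$. Hence
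\begin{equation}\label{eq.Z}
\mu(Z^2)\le Ct\rho^{\delta'}=Ct^{-\eta_1}.
\end{equation}

Let $W_i=(o_{i-m},\dots,o_{i+m})$, where $m=\lceil C_1\log t\rceil$. Choose $C_1$ so large that, for large $t$, the orbits of two points with the same word $W_0$ stay $\rho$-close during the time interval $[0,R_0]$. Fix one representative point for each word. Call a word {\it bad} for $x'$ if the orbit of its representative spends time at least $\varepsilon$ in $Z^1$ during $[0,R_0]$.

Every point with a bad word spends time at least $\varepsilon$ in $Z^2$ during $[0,R_0]$. Since $\inf\hat R>0$, the image of $\mathbf P\times\Leb|_{[0,R_0]}$ under $(\omega,s)\mapsto\varphi_s\pi(\omega)$ is at most a constant times $\mu$. So \eqref{eq.Z} gives, for each $x'$,
\begin{equation}\label{eq.bad}
\sum_{W\ {\rm bad}}\mathbf P(W_0=W)\le C_\varepsilon\,t^{-\eta_1}.
\end{equation}

\noindent{\bf Claim.} {\it The probability that $W_i$ is bad for $x'$ tends to $0$ as $t\to\infty$, uniformly in $i\ge m$.}

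\smallskip
Let $h$ be the entropy of the process $(o_n)$. Consider the two numbers
\[
\mathbf P(W_i=W)\qquad\text{and}\qquad\mathbf P\big(W_i=W\mid o_n,\ n<i-m\big),
\]
evaluated at the observed word $W=W_i$. By Lemma~\ref{lem.finite}, both equal $e^{-(2m+1)h+o(m)}$ in probability. For the first, this is the Shannon-McMillan-Breiman theorem for countable alphabets \cite{Chu}. For the second, it is the ergodic theorem applied to the information of $o_0$ given the past. By stationarity, this is uniform in $i$. So, with probability tending to $1$, the second number is at most $t^{\eta_1/2}$ times the first.

For $i\ge m$, the loops $o_n$ with $n<i-m$ include those generating $\cG$. Hence further conditioning on $x'$ does not change the second number. By \eqref{eq.bad}, the probability in the claim is at most $o(1)+C_\varepsilon t^{-\eta_1/2}$. This proves the claim.

\smallskip
The time interval $[0,t]$ is covered by the loops $o_i$ with $0\le i\le t/\inf\hat R$. If $W_i$ is not bad, the orbit of $\pi(\sigma_v^i\omega)$ spends time less than $\varepsilon$ in $Z$ during $[0,R_0]$. The expected time that $x$ spends within $\rho$ of $\varphi_{[0,Lt]}x'$ during the $i$-th loop is therefore at most
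\[
\mathbf E[\hat R_v\mathbf 1_{\hat R_v>R_0}]+\mu(M\setminus E')\,\mathbf E\hat R_v+\varepsilon+R_0\,\mathbf P(W_i\text{ is bad}).
\]
Sum over $i$, using the claim and $m=o(t)$. The upper limit of the expectation of the quantity in (U3) is at most $(2+\mathbf E\hat R_v)\,\varepsilon/\inf\hat R$. Since $\varepsilon$ is arbitrary, (U3) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.K}]
Case (1) follows from Propositions~\ref{pro.K} and \ref{pro.hyperbolic}. If $\delta^u(\mu)>2r$, use Propositions~\ref{pro.K} and \ref{pro.general}. If $\delta^s(\mu)>2r$, apply the previous case to $-X$. This is legitimate because reversing the flow boxes shows that $\bP_r$ is also a measure of the form \eqref{eq.series} for $-X$, and reversing time does not change the Pinsker algebra.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\part{Optimality}\label{part.sharp}

This part is independent of the preceding ones, and its notation is local to it.

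\section{Subshifts with bounded Birkhoff sums}\label{sec.subshift}

For a bounded operator $B$ between Hilbert spaces, let $a_n(B)$ be its distance in operator norm to the operators of rank at most $n$.

\begin{pro}\label{pro.subshift}
Let $\cA$ be a finite alphabet, let $H,H'$ be real Hilbert spaces, and let $F:\cA^\bZ\to H$ be H\"older continuous. Let $B:H\to H'$ be a bounded operator with $a_n(B)\le Cn^{-1/2-\kappa}$ for some $\kappa>0$. For every $\varepsilon>0$ there are a vector $v\in H'$ and a subshift $\Omega\subset\cA^\bZ$ carrying an ergodic measure of entropy at least $\log\#\cA-\varepsilon$, such that
\[
\sup_{\omega\in\Omega}\ \sup_{n\ge1}\ \Big\|\sum_{i=0}^{n-1}BF(\sigma^i\omega)-nv\Big\|<\infty .
\]
\end{pro}

\begin{proof}
We may assume $\kappa\le1/4$. Let $\vartheta\in(0,1)$ be such that $\|F(\omega)-F(\omega')\|\le C\vartheta^n$ whenever $\omega_i=\omega_i'$ for $|i|<n$. For a word $w$, let $S(w)$ be the sum of $F$ over one period of the periodic sequence $w^\infty$.

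Suppose that $w$ occurs in a sequence, preceded by its own last $j$ letters and followed by its own first $j$ letters. Summing a geometric series, we see that the sum of $F$ over this occurrence differs from $S(w)$ by at most $C\vartheta^j$. In particular, if $w$ and $w'$ have the same first $j$ and the same last $j$ letters, then
\begin{equation}\label{eq.additive}
\|S(ww')-S(w)-S(w')\|\le C\vartheta^j .
\end{equation}

\noindent Step 1: A covering estimate.

\smallskip
Put $n_j=\lceil2^{j(1-\kappa)}\rceil$. Since $(1-\kappa)(\frac12+\kappa)\ge\frac12+\frac\kappa4$, we have $a_{n_j}(B)\le C2^{-j(1/2+\kappa/4)}$. A ball in dimension $n_j$ is covered by $(3\cdot2^j)^{n_j}$ balls of $2^{-j}$ times its radius. Hence the image under $B$ of any ball of radius $R$ is covered by $(3\cdot2^j)^{n_j}$ sets of diameter at most $C_2R\,2^{-j(1/2+\kappa/4)}$, where $C_2$ depends only on $B$.

\medskip
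\noindent Step 2: Nested families of words.

\smallskip
Fix a large $j_0$. For $j\ge j_0$ we construct nonempty sets $\mathcal W_j$ of words of length $2^j$ and radii $R_j$ such that:
\begin{enumerate}[label={\rm(W\arabic*)}]
\item all words of $\mathcal W_j$ have the same first $j$ and the same last $j$ letters;
\item $S(\mathcal W_j)$ lies in a ball of radius $R_j$;
\item if $j>j_0$, each word of $\mathcal W_j$ is a concatenation of two words of $\mathcal W_{j-1}$, and $BS(\mathcal W_j)$ has diameter at most $C_2R_j2^{-j(1/2+\kappa/4)}$.
\end{enumerate}
Let $\mathcal W_{j_0}$ consist of all words with one prescribed beginning and one prescribed end, and take any $R_{j_0}>2^{j_0}\sup\|F\|$.

Given $\mathcal W_j$, let $z$ be the mean of $S$ over $\mathcal W_j$. For independent uniform $w,w'\in\mathcal W_j$, the mean of $\|S(w)+S(w')-2z\|^2$ is twice the variance of $S(w)$, so it is at most $2R_j^2$. By Markov's inequality, this quantity is at most $2(1+j^{-2})R_j^2$ for a fraction at least $j^{-2}/2$ of the pairs. By \eqref{eq.additive}, their concatenations satisfy (W2) with
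\[
R_{j+1}=\sqrt{2(1+j^{-2})}\,R_j+C\vartheta^j .
\]
Sort these concatenations by their first and last $j+1$ letters, and by a set of the cover from Step 1 that contains their image under $BS$. Let $\mathcal W_{j+1}$ be the largest class. Then (W1)--(W3) hold, and
\[
\log\#\mathcal W_{j+1}\ge2\log\#\mathcal W_j-Cj\,2^{j(1-\kappa)}
\]
with $C$ independent of $j_0$. For $j_0$ large it follows that $2^{-j}\log\#\mathcal W_j\ge\log\#\cA-\varepsilon$ for all $j\ge j_0$.

From now on constants may depend on $j_0$. The recursion gives $R_j\le C2^{j/2}$. So $BS(\mathcal W_j)$ has diameter at most $C2^{-j\kappa/4}$ for $j>j_0$.

\medskip
\noindent Step 3: The subshift.

\smallskip
Let $\Omega_j$ consist of all shifts of bi-infinite concatenations of words of $\mathcal W_j$. These subshifts decrease, and each has topological entropy at least $\log\#\cA-\varepsilon$. By the variational principle and upper semicontinuity of entropy, $\Omega=\bigcap_j\Omega_j$ carries an ergodic measure with at least this entropy.

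Put $e_j=2^{-j\kappa/4}+\vartheta^j$ and choose $v_j\in BS(\mathcal W_j)$. By \eqref{eq.additive} and Step 2, $\|v_{j+1}-2v_j\|\le Ce_j$. So $2^{-j}v_j$ converges to a vector $v$, and $\|v_j-2^jv\|\le Ce_j$.

Let $\omega\in\Omega$ and $n\ge1$. Take $j_1>j_0$ with $2^{j_1}\ge n$. Parse $\omega$ into words of $\mathcal W_{j_1}$, and split these repeatedly in halves. The interval $[0,n)$ is then a disjoint union of at most two blocks of each level $j_0<j\le j_1$ and a bounded number of other positions. By (W1) and the observation preceding \eqref{eq.additive}, the sum of $BF-v$ over a block of level $j$ has norm at most $Ce_j$. Since $\sum_je_j<\infty$, the proposition follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Suspensions of toral automorphisms}\label{sec.anosov}

Let $\mathsf A$ be a hyperbolic automorphism of $\bT^D$, where $D=d-1$, and let $h$ be its topological entropy. Write $H^s$ for the real Sobolev spaces on $\bT^D$. If $s>D/2$, the map sending $y$ to the Dirac mass $\delta_y$ is H\"older continuous from $\bT^D$ to $H^{-s}$.

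\begin{lem}\label{lem.toral}
Let $s>D/2$ and let $B:H^{-s}\to H'$ be a bounded operator with $a_n(B)\le Cn^{-1/2-\kappa}$ for some $\kappa>0$. For every $\varepsilon>0$ there are $v\in H'$ and an ergodic $\mathsf A$-invariant measure $\nu$, of positive entropy and of pointwise dimension greater than $D-\varepsilon$, such that $\sum_{0\le i<n}B\delta_{\mathsf A^iy}-nv$ is bounded uniformly in $n\ge1$ and in $y$ in the support of $\nu$.
\end{lem}

\begin{proof}
Fix a small $\varepsilon'>0$. A Markov partition represents $\mathsf A$ as a H\"older, bounded-to-one factor of a mixing subshift of finite type \cite{Bow}. For large $p$, the set $\cA$ of loops of length $p$ at a fixed state satisfies $\log\#\cA\ge p(h-\varepsilon')$. Concatenating loops gives a H\"older, bounded-to-one map $\pi:\cA^\bZ\to\bT^D$ with $\pi\circ\sigma=\mathsf A^p\circ\pi$.

Apply Proposition~\ref{pro.subshift} with $\varepsilon'$ to $F(\omega)=\sum_{0\le i<p}\delta_{\mathsf A^i\pi(\omega)}$. Push the resulting measure forward by $\pi$, and average its images under $\mathsf A^i$ for $0\le i<p$. This gives an ergodic measure $\nu$ of entropy at least $h-2\varepsilon'$. Dividing the vector of Proposition~\ref{pro.subshift} by $p$, we get the required bound on the sums.

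Let $\lambda_i\ne0$ be the Lyapunov exponents of $\mathsf A$, with multiplicities $m_i$. By Ledrappier-Young \cite{LY}, there are $\gamma_i\in[0,m_i]$ such that the entropy of $\nu$ equals both $\sum_{\lambda_i>0}\lambda_i\gamma_i$ and $\sum_{\lambda_i<0}|\lambda_i|\gamma_i$. By Barreira-Pesin-Schmeling \cite{BPS}, the pointwise dimension of $\nu$ exists almost everywhere and equals $\sum_i\gamma_i$. Both entropy sums equal $h$ when $\gamma_i$ is replaced by $m_i$. Hence
\[
D-\sum_i\gamma_i\le\frac{4\varepsilon'}{\min_i|\lambda_i|},
\]
which is less than $\varepsilon$ for small $\varepsilon'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.sharp}]
For $\psi\in C^r(M)$, put $\bar\psi(y)=\int_0^1\psi(\varphi_ty)\,dt$ for $y\in\bT^D$. The map $\psi\mapsto\bar\psi$ is bounded from $C^r(M)$ to $H^{s'}$ for every $s'<r$.

Let $\mu$ be the suspension of a measure $\nu$ given by Lemma~\ref{lem.toral}. Then $\delta(\mu)$ is the dimension of $\nu$, and $(\varphi^\tau,\mu_\tau)$ is the special flow over $(\mathsf A,\nu)$ under $\bar\tau$. It is trivial if $\bar\tau$ is measurably cohomologous to a constant.

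We use two standard facts. First, for $s<s'$ the inclusion $\iota:H^{-s}\to H^{-s'}$ satisfies $a_n(\iota)\le Cn^{-(s'-s)/D}$, by truncation of Fourier series. Second, if $U$ is unitary and the sums $\sum_{0\le i<n}U^iz$ are bounded, then $z=z'-Uz'$, where $z'$ is a weak limit point of their Ces\`aro means.

For Item (1), choose $D/2<s<s'<r$. Define $B_1:H^{-s'}\to L^2(\bP)$ by $(B_1\zeta)(\psi)=\langle\zeta,\bar\psi\rangle$. The square of its Hilbert-Schmidt norm is $\int\|\bar\psi\|^2_{H^{s'}}\,d\bP<\infty$, so $a_n(B_1)\le Cn^{-1/2}$. The operator $B=B_1\iota$ satisfies
\[
a_{2n}(B)\le a_n(B_1)\,a_n(\iota)\le Cn^{-1/2-(s'-s)/D}.
\]
Lemma~\ref{lem.toral} gives $\nu$ and $v\in L^2(\bP)$. The function $(\psi,y)\mapsto\bar\psi(y)-v(\psi)$ has bounded Birkhoff sums in $L^2(\bP\times\nu)$ under ${\rm id}\times\mathsf A$, so it is a coboundary. By Fubini's theorem, $\bar\psi$ is cohomologous to a constant for $\bP$-almost every $\psi$. The same then holds for $\tau_0+\bar\psi$.

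For Item (2), choose $D/2<s<s'<r$ with $s'-s>D/2$, which is possible because $r>D$. Apply Lemma~\ref{lem.toral} with $B=\iota$. For every $\tau\in C^r(M)$, the Birkhoff sums of $\bar\tau-\langle v,\bar\tau\rangle$ are bounded on the support of $\nu$. Hence $\bar\tau$ is cohomologous to a constant.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\part*{Appendix: standard proofs}
\addcontentsline{toc}{part}{Appendix: standard proofs}

\section{Proofs for Part I}

\begin{proof}[Proof of Lemma~\ref{lem.total}]
The functions have mean zero because $A\ge1$. Let $\Psi\in L^2(\mu_\tau)$ be orthogonal to all their translates, and put $\Psi_y(t)=\Psi(\varphi^\tau_ty)$. For each $t$ and $l$, the function
\[
y\longmapsto\int\Psi_y(t+s)\,w_l^{(A)}(s)\,ds
\]
belongs to $L^2(\nu)$ and is orthogonal to $\cD$. So, for almost every $y$, it vanishes for all $l$ and all rational $t$, and by continuity for all $t$.

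Letting $l\to\infty$ shows that the $A$-th distributional derivative of $\Psi_y$ is zero. Thus $\Psi_y$ is a polynomial. By the ergodic theorem the time averages of $|\Psi_y|^2$ converge to a finite limit, so $\Psi_y$ is constant. Hence $\Psi$ is invariant, and therefore constant.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.char}]
Let $\phi$ be the characteristic function of one coefficient. Its density is smooth and compactly supported, so $|\phi(u)|\le(1+u^2)^{-A}$ outside a compact interval. The variance is positive, and $|\phi(u)|<1$ for $u\ne0$. So on that interval $|\phi(u)|\le e^{-c'u^2}\le(1+c'u^2/A)^{-A}$ for some $c'>0$. Hence $|\phi(u)|\le(1+c''u^2)^{-A}$ on $\bR$ for some $c''>0$, and
\[
|\bE\,e^{i\xi Z}|\le\prod_q(1+c''\alpha_q^2\xi^2)^{-A}\le(1+c''\sigma^2\xi^2)^{-A}.\qedhere
\]
\end{proof}

\section{Proofs for Part III}

\begin{proof}[Proof of Lemma~\ref{lem.delta}]
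With $s$ as in (U2), define
\[
\Delta^\tau(z,z')=\int_0^s\tau(\varphi_uz')\,du-\int_0^\infty\big(\tau(\varphi_{s-u}z')-\tau(\varphi_{-u}z)\big)\,du .
\]
Functions of class $C^r$ are H\"older continuous. So the last integral converges exponentially fast, and the functional is bounded on $C^r(M)$.

Let $\tau>0$ and $t=\int_0^a\tau(\varphi_{-u}z)\,du$. Then $\varphi^\tau_{-t}z=\varphi_{-a}z$. Also $\varphi_{s-a}z'=\varphi^\tau_{t'}z'$, where $t'-(\Delta^\tau(z,z')-t)$ is exponentially small in $a$. The numbers $a$ and $t$ are comparable and the speed of $\varphi^\tau$ is bounded, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.pinsker}]
For each $z_0\in M$, the monotone function $\rho\mapsto\mu_\tau(B(z_0,\rho))$ is differentiable at almost every $\rho$. Using balls with such radii, we obtain an increasing sequence of finite partitions $\cP_j$, with diameters tending to $0$, such that
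\[
\mu_\tau\{z:B(z,\rho)\not\subset\cP_j(z)\}\le C_j\,\rho\qquad\text{for all }\rho>0 .
\]
By the Borel-Cantelli lemma, for almost every $z$ and all large $n$, the ball of radius $n^{-2}$ around $\varphi^\tau_{-n}z$ lies in one atom of $\cP_j$. For such $z$, every $z'$ as in the statement satisfies $\cP_j(\varphi^\tau_{-n}z')=\cP_j(\varphi^\tau_{-n}z)$ for all large $n$.

By the theory of Rokhlin and Sinai \cite{Rok}, $\Pi$ is generated modulo null sets by the increasing sequence of tail $\sigma$-algebras
\[
\bigcap_{m\ge1}\ \bigvee_{n\ge m}\varphi^\tau_n\cP_j,\qquad j\ge1 .
\]
Each tail set has a Borel version which is determined by the sequence $(\cP_j(\varphi^\tau_{-n}z))_{n\ge1}$ and is unaffected by changing finitely many of its terms. The indicator functions of these versions have the required property.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
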